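\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Localization Length for Two-Dimensional Band GOE Matrix.]{Conductance and Localization Length for Two-Dimensional Random Band GOE Matrix.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bulk localization length of the two-dimensional block GOE band matrix is at most $\exp(C\lambda^2W^2)$, the order predicted by scaling theory. Here $W$ is the band width, $\lambda$ is a sufficiently small fixed coupling between adjacent blocks, and $C$ is an absolute constant. The proof has two ingredients. First, \emph{the Green function at a bulk energy cannot distinguish a GOE block from a slightly modified GOE block plus an independent Cauchy perturbation}, up to exponentially small errors. Second, when a Cauchy perturbation is revealed gradually, \emph{a conductance $\sigma$ is halved each time the length scale is multiplied by $W^Ce^{C\sigma}$}.
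\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Lambda$ be a finite subset of $\Z^2$ or a two-dimensional discrete torus. Define a real symmetric matrix with $n\times n$ blocks by
\[
H_\Lambda(x,y)=\begin{cases}V_x,&x=y,\\ \lambda T_{xy},&x,y\text{ nearest neighbors},\\ 0,&\text{otherwise.}\end{cases}
\]
The blocks are independent apart from the constraint $T_{yx}=T_{xy}^t$. The density of $T_{xy}$ is proportional to $e^{-\frac n2\tr T^tT}$. The block $V_x$ has the GOE law $\mu$, whose density $g(V)$ is proportional to $e^{-\frac n4\tr V^2}$. This is Wegner's real orbital model \cite{We}. For $n=W^2$ it is a two-dimensional band matrix of width $W$.

Write $G_\Lambda(z;i,j)$ for the entries of $(H_\Lambda-z)^{-1}$, and $|i-j|$ for the distance between the sites that carry the indices $i$ and $j$.

\begin{thma}
For every $\kappa\in(0,1)$ there is $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$ and $n\ge n_0(\kappa,\lambda)$. Put
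\[
\xi=\exp(C\lambda^2n),
\]
where $C$ is an absolute constant. On every torus, with $(E_k,\psi_k)$ the normalized eigenpairs,
\begin{gather*}
\sup_{|E|\le2-\kappa}\E|G_\Lambda(E;i,j)|^{1/4}\le n\,e^{-|i-j|/\xi},\\
\E\sum_{|E_k|\le2-\kappa}|\psi_k(i)||\psi_k(j)|\le n^Ce^{-|i-j|/\xi}.
\end{gather*}
The operator on $\Z^2$ almost surely has pure point spectrum in $(-2+\kappa,2-\kappa)$, with exponential dynamical localization at the same rate.
\end{thma}

To state the comparison behind Theorem A, let $h$ be a centered Gaussian vector in $\R^n$ with covariance $n^{-1}I$. Let $\vartheta_v$ be the law of $vhh^t$, and put
\begin{equation}\label{eq:C}
\omega=e^{-n/2},\qquad \cC=\frac n\pi\int_\R\frac{\vartheta_v-\vartheta_0}{v^2+\omega^2}\,dv,\qquad \nu_\gamma=e^{\gamma\cC}.
\end{equation}
Products and exponentials of measures refer to convolution. Thus $\nu_\gamma$ is the law of $\omega\sum_k\zeta_kh_kh_k^t$, where the $\zeta_k$ are standard Cauchy variables and the number of terms is Poisson with mean $\gamma n/\omega$. Let $\mu^\circ$ be the law of $V/\sqrt2$. Write $\E_\nu$ when the diagonal blocks have law $\nu$.

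\begin{thmb}
Let $\kappa,a\in(0,1)$ and $K\ge1$. There are $\lambda_0,c>0$ such that for $\lambda\le\lambda_0$, large $n$ and $|E|\le2-\kappa$ there exist probability measures $\mu_\gamma$, $e^{-cn}\le\gamma\le n^{-1-a}$, with the following properties. Set $\mu_0=\mu$.

\smallskip
$(1)$ $\mu_\gamma=\hat\mu_\gamma*\mu^\circ$, where $\frac12\le d\hat\mu_\gamma/d\mu^\circ\le2$.

\smallskip
$(2)$ If $\gamma'=0$ or $e^{-cn}\le\gamma'\le\gamma$, then for all finite $\Lambda\subset\Z^2$ and $0<\eta\le1/n$,
\[
\Big|\E_{\mu_\gamma*\nu_{\gamma-\gamma'}}|G_\Lambda(E+i\eta;i,j)|^2-\E_{\mu_{\gamma'}}|G_\Lambda(E+i\eta;i,j)|^2\Big|\le|\Lambda|\,\eta^{-14}\gamma^K .
\]
\end{thmb}

Partition $\Z^2$ into squares of side $L$, called \emph{tiles}. Fix a central tile, and let $Q_k$ be the square of $(2k+1)^2$ tiles around it. Put $Q=Q_{n^2+n+1}$, and let $R$ be the side of $Q$.

\begin{thmc}
Under the assumptions of Theorem A there is $L$ with $e^{\lambda^2n}\le L\le e^{C\lambda^2n}$ such that
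\[
\E|G_B(E;i,j)|^{1/4}\le R^{-4}
\]
whenever $|E|\le2-\kappa$, $B\subset Q$ is a union of tiles, $i$ is in the central tile, and $j$ is in the outermost layer of tiles of $Q$.
\end{thmc}

\begin{remark}
$(1)$ In dimension one, upper bounds on the localization length go back to Schenker \cite{Sch} and were improved in \cite{PSSS,CS,CPSS}. Goldstein \cite{Go} announced the bound $W^2\log^3W$, and Drogin \cite{Dr} proved the sharp bound $W^2$. The matching delocalization is in \cite{YY,ER}.

In dimension two, scaling theory \cite{AALR} predicts that $\log\xi$ is proportional to the classical conductance, which here has order $\lambda^2W^2$. For the complex Hermitian model there are lower bounds $W^C$ for every $C$ \cite{DYYY} and $\exp(W^{1-\eps})$ \cite{LY}. Localization for the present model was proved in \cite{PSSS} when $\lambda^2n$ is small. The preprint \cite{OA} obtains pure point spectrum for the planar Anderson model with uniform potential at every disorder, but gives no bound on the localization length. Theorem A gives the predicted upper bound. In particular, a band matrix of size $N$ is localized once $\lambda W\le c\sqrt{\log N}$.

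\smallskip
$(2)$ We do not treat the spectral edges or couplings $\lambda>\lambda_0$, and we prove no lower bound on $\xi$. The coupling is taken small so that Theorem B holds and its range reaches the scale $\exp(C\lambda^2n)$.

\smallskip
$(3)$ Absorbing ports, their Dirichlet energy, and its decrease when a port is replaced by a Cauchy potential appear in \cite{OA}; the underlying identity is Lloyd's \cite{Ll}. In \cite{OA} the ports are realized by rare resonant configurations. For GOE blocks such configurations are exponentially unlikely in $n$, and Theorem B replaces them by analytic continuation. Sections~\ref{sec:ports} and~\ref{sec:main} give the rate at which the energy decreases.
\end{remark}

Throughout, $n$ is large and $|E|\le2-\kappa$. The Hilbert--Schmidt norm is $\|\cdot\|_2$, and $\im A=(A-A^*)/2i$.

\section{Variables Change. Analytic Continuation in One Block.}\label{sec:block}
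This section concerns a single GOE matrix $V$. Put $M=V-E+\Sigma$, where $\Sigma$ is a fixed complex symmetric matrix with $\im\Sigma\le-\eta$ and $0<\eta\le1$. Call a matrix \emph{$\delta$-small} if at most $\delta n$ of its singular values exceed $\delta$. Constants here may depend on $\kappa$.

\begin{prop}\label{prop:quad}
Let $0<v_0<1$. There are $C_0=C_0(\kappa,v_0)$ and, for each integer $D\ge1$, a real signed measure
\[
\cD_D=\sum_{|j|\le D}\alpha_j\vartheta_{jv_0/D},\qquad \sum\alpha_j=0,\qquad\sum|\alpha_j|\le nC_0^D,
\]
independent of $\Sigma$, with the following property. For every $\rho>0$ there are $\delta,c>0$ such that, if $\Sigma$ is $\delta$-small and
\[
\Phi(X)=\E\big|u_0+u'\cdot(M+X)^{-1}u\big|^2,\qquad u_0\in\C,\quad u,u'\in\C^n,\quad|u_0|,|u|,|u'|\le1,
\]
then
\begin{equation}\label{eq:quad}
\Big|\int\Phi\,d(\cC-\cD_D)\Big|\le n^2\eta^{-10}C_0^D(\rho^D+e^{-cn}).
\end{equation}
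\end{prop}

By continuity we may assume that $u$ is random, independent of $V$, with a density $\varphi$ on the unit ball. For real symmetric $X$ put $\psi_X=(M+X)^{-1}u$. Given $\psi$, let $P$ be the orthogonal projection onto the plane spanned by $\re\psi$ and $\im\psi$, and set
\[
\Pi_\psi X=X-P^\perp XP^\perp .
\]
Then $\Pi_\psi$ is an orthogonal projection of rank $2n-1$ on real symmetric matrices, and $(\Pi_\psi X)\psi=X\psi$. Abbreviate $\Pi=\Pi_{\psi_0}$.

\begin{lemma}\label{lem:plane}
$(i)$ For every measurable $f\ge0$,
\[
\E f\big(\psi_X,\Pi_{\psi_X}(V+X)\big)=\E\Big[f(\psi_0,\Pi V)\,\frac{|\det(M+P^\perp XP^\perp)|^2}{|\det M|^2}\,e^{\frac n2\tr V\Pi X-\frac n4\|\Pi X\|_2^2}\Big].
\]

$(ii)$ For every $\eps>0$ there are $\delta,c>0$ such that for $\delta$-small $\Sigma$,
\[
\pr\{\|\Pi(V-E)\|_2>\eps\}\le\eta^{-8}e^{-cn}.
\]
\end{lemma}

\begin{proof}
$(i)$ The pair $(V,\psi_X)$ has density $g(V)\varphi((M+X)\psi)|\det(M+X)|^2$. For fixed $\psi$, take $V+\Pi_\psi X$ as the new variable, and compare with the same density for $X=0$.

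\smallskip
$(ii)$ Put $t=1-\kappa/4$. Take $\beta\ll\kappa\eps^2$ and $\delta\ll\beta^3$. Then $J=[E/t-\beta,E/t+\beta]$ lies in $(-2,2)$. Outside an event of probability $e^{-cn}$, we have $\|V\|\le3$ and the spectral distribution of $V$ is as close to the semicircle law as we wish. We consider only such $V$.

We claim that for $|E'|\le2$, $y\in[\beta,2\beta]$ and $s\in\{1,t\}$, the matrix $A=V-E'-iy+s\Sigma$ satisfies
\begin{equation}\label{eq:det}
\begin{gathered}
\log|\det A|=n\Big(\frac{E'^2}4-\frac12\Big)+\sum_{j\le\delta n}\log(1+s_j(\Sigma))+O(\beta n),\\
|\tr A^{-1}|\le Cn,
\end{gathered}
\end{equation}
where $s_j$ denotes singular values in decreasing order. Indeed, all $s_j(A)\ge\beta$, and $|s_j(A)-s\,s_j(\Sigma)|\le6$. This accounts for the first $\delta n$ singular values. Moreover, $A$ differs from $V-E'-iy$ by a matrix of norm at most $\delta$ plus one of rank at most $\delta n$. Interlacing then handles the other singular values, and the resolvent identity gives the trace bound.

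The function $y\mapsto\log|\det A|$ has derivative $\im\tr A^{-1}\ge0$. Hence \eqref{eq:det} is an upper bound at $y=0$. As $\im\tr A^{-1}$ is positive and harmonic in $E'+iy$, its average over $J$ is at most $Cn$ for every $0<y\le\beta$. By Markov's inequality, \eqref{eq:det} holds at $y=0$ for at least half of the $E'\in J$. For those $E'$,
\begin{equation}\label{eq:ratio}
\frac{|\det M|^2}{|\det(V-E'+t\Sigma)|^2}\le\exp\Big(\frac n2(E^2-E'^2)+C\beta n\Big).
\end{equation}

Now fix $E'\in J$, put $Y=\Pi_\psi(V-E)$, and change variables:
\[
V'=P^\perp VP^\perp+tY+E'P,\qquad M'=V'-E'+t\Sigma .
\]
Then $M'\psi=tM\psi$ and $dV'=t^{2n-1}dV$. The function $g(V')t^{-2n}\varphi(M'\psi/t)|\det M'|^2$ is a probability density in $(V',\psi)$. So the probability of any event is at most the supremum over it of $g(V)|\det M|^2/(g(V')|\det M'|^2)$. Here
\[
\log\frac{g(V)}{g(V')}=-\frac n4\Big((1-t^2)\|Y\|_2^2+2(E-tE')\tr Y\Big)-\frac n2(E^2-E'^2).
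\]
Since $V'-V$ has rank at most $4$ and bounded norm, replacing the denominator in \eqref{eq:ratio} by $|\det M'|^2$ costs a factor $C\eta^{-8}$. Hence the event that $\|Y\|_2>\eps$ and \eqref{eq:ratio} both hold has probability at most $\eta^{-8}\exp(-n\kappa\eps^2/16+C\beta n)$. Averaging over $E'\in J$ proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
The polynomial $q_0(v)=1-Ev+v^2$ has two non-real roots. Let $\Omega$ be the Riemann sphere with the discs of radius $\rho$ about these roots removed; we may assume that $\rho$ is small. Take $\eps\ll\rho$, and call $\{\|\Pi_{\psi_X}(V+X-E)\|_2\le\eps\}$ the good event.

\smallskip
\emph{The weight.} Let $\mathsf w(v)$ be the weight in Lemma~\ref{lem:plane}$(i)$ for $X=vhh^t$, averaged over $h$. Write $Ph=\sqrt x\,\theta$ with $|\theta|=1$, and put
\[
\alpha=\theta\cdot V\theta,\qquad w=P^\perp V\theta,\qquad y=v^2x .
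\]
If $\|\Pi(V-E)\|_2\le\eps$, then $|\alpha-E|\le\eps$ and $|w|\le\eps$. Integrating out $h_\perp=P^\perp h$ gives
\begin{gather*}
\mathsf w(v)=\frac n2\,\E_\theta\int_0^\infty e^{-nf/2}(1+y)\,\mathcal P\,dx,\\
f=x(1-\alpha v)+\frac{v^2x^2}2+\log(1+y)-\frac{|w|^2y}{1+y}.
\end{gather*}
Here $\mathcal P$ is the mean of $(1+vh_\perp^tM^{-1}h_\perp)(1+vh_\perp^t\overline M^{-1}h_\perp)$ for Gaussian $h_\perp$ with mean $v\sqrt x\,w/(1+y)$ and covariance $P^\perp/(n+ny)$. It is a polynomial in $v$, $y/(1+y)^2$ and $1/(1+y)$, of degree two in $v$, with coefficients $O(\eta^{-2})$.

Let $v$ be real. Using $\log(1+y)\ge2y/(2+y)$,
\[
|v|x=\sqrt{xy}\le\tfrac12x(1+y/2)+\tfrac12\log(1+y).
\]
Since $|\alpha|\le2-\kappa/2$, it follows that $f\ge c\log(1+(1+v^2)x)$.

Put $q=1-\alpha v+(1-|w|^2)v^2$. On $\Omega$ we have $|q|\ge c\rho(1+|v|^2)$. Substitute $x=s/q$, and keep only $0\le s\le c\rho^2$. For real $v$ this changes $\mathsf w$ by at most $\eta^{-2}e^{-cn}$. In the remaining range $f=s+O(s^2/\rho^2)$ and $|y|\le\frac12$, for all $v\in\Omega$. So the truncated integral is holomorphic on $\Omega$ and bounded there by $C_\rho\eta^{-2}$.

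\smallskip
\emph{The bad event.} By what we have shown, the probability of the good event is within $\eta^{-2}e^{-cn}$ of a function $m(v)$ that is holomorphic on $\Omega$ and bounded by $C_\rho\eta^{-2}$. For real $|v|\le\eps/10$, apply Lemma~\ref{lem:plane}$(ii)$ to $\Sigma+vhh^t$ and $\eps/2$. Since $|h|\le2$ except with probability $e^{-cn}$, we get $|m-1|\le\eta^{-8}e^{-cn}$ on this segment. By the two-constants theorem, the same bound with a smaller $c$ holds on all of $\R$. Thus the bad event is unlikely for every real $v$.

Write $\Phi(v)=\int\Phi\,d\vartheta_v$. We conclude that on $\R$
\[
\Phi=\tilde\Phi+O(\eta^{-10}e^{-cn}),
\]
where $\tilde\Phi$ is holomorphic on $\Omega$ and bounded by $C_\rho\eta^{-4}$.

\smallskip
\emph{Quadrature.} Choose the $\alpha_j$ so that $\cD_D$ and $\cC$, viewed as functionals in $v$, agree on all $p(v)/q_0(v)^D$ with $\deg p\le2D$. This class contains the constants, so $\sum\alpha_j=0$. The nodes $v_j=jv_0/D$ satisfy $\prod_{k\ne j}|v_j-v_k|\ge(v_0/e)^{2D}$. Hence the Lagrange basis of the class has $C^2(\R)$ norms at most $C_0^D$, which bounds the $\alpha_j$.

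Truncating the two Laurent series of $\tilde\Phi$ at order $D$ gives a member of the class. The error is at most $C_\rho\eta^{-4}(C\rho)^D$ in $C^2(\R)$. Finally, $(\Phi-\tilde\Phi)''=O_\rho(\eta^{-4})$. Use this for $|v|\le e^{-cn/2}$ in \eqref{eq:C}, and the uniform bound for the other $v$. After enlarging $C_0$ we obtain \eqref{eq:quad}.
\end{proof}

\section{Ports. Flow Equation.}\label{sec:ports}
Let $H$ be a real symmetric block matrix on a finite set $\Lambda\subset\Z^2$. A \emph{port} $v$ consists of a site $x_v$, a real vector $y_v$ supported in the block at $x_v$, and a number $\zeta_v$ with $\eta_v=-\im\zeta_v\ge0$. The port is \emph{open} if $\zeta_v=-i$. To \emph{close} it means to replace $\zeta_v$ by an independent standard Cauchy variable. Put
\[
G=\Big(H-E+\sum_v\zeta_vy_vy_v^t\Big)^{-1},\qquad S_{vw}=\delta_{vw}+2i\sqrt{\eta_v\eta_w}\,y_v^tGy_w,\qquad p_{vw}=|S_{vw}|^2 .
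\]
The inverses exist almost surely when the diagonal blocks have densities. The matrix $S$ is symmetric, and it is unitary by the resolvent identity. So $p$ is symmetric and stochastic. For a vector-valued function $f$ on $\Lambda$, and for $k\ge1$, define
\begin{gather*}
Z(f)=\frac12\sum_{v,w}p_{vw}|f(x_v)-f(x_w)|^2,\qquad\tau_v=1-p_{vv},\\
m_k(v)=\sum_wp_{vw}|x_w-x_v|^k,\qquad b_v=\sum_wp_{vw}(x_w-x_v).
\end{gather*}
The \emph{energy} $Z$ is $Z(f)$ for $f(x)=x$. Put $X=\operatorname{diag}(x_v)$ and $F=S^*XS-X$. These have two components, and squared norms are summed over both. Note that
\[
SF=[X,S],\qquad F_{vv}=b_v,\qquad\|F\|_2^2=2Z .
\]

We close a set $I$ of open ports gradually, by the equation
\[
d\zeta_v=-2i\eta_v\,dB_v .
\]
The $B_v$ are independent complex Brownian motions run at adapted rates, $d\langle B_v,\bar B_v\rangle=r_v\,dt$ with $0\le r_v\le1$. Outside $I$ we take $r_v=0$. On $I$ we take $r_v=1$ from some fixed time on. Sums marked with a prime have all indices in $I$. Put
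\[
\mathcal Q_0={\sum}'|b_v|^2,\qquad\mathcal Q_1={\sum}'p_{vw}|F_{vw}|^2,\qquad\mathcal Q_2={\sum}'p_{vw}p_{vz}|F_{wz}|^2 .
\]

\begin{prop}\label{prop:flow}
$(0)$ As $t\to\infty$, the $\zeta_v$ with $v\in I$ converge to independent standard Cauchy variables.

\smallskip
$(1)$ $Z(f)$ is a supermartingale. Its quadratic variation grows at rate at most $2\sum_vr_v\big(\sum_wp_{vw}|f(x_v)-f(x_w)|^2\big)^2$. The drift of $Z$ is $-\sum_vr_v|b_v|^2$. In particular, closing ports does not increase $\E Z$.

\smallskip
$(2)$ $\tau_v^{1/2}\exp\big(\frac14\int r_v\,dt\big)$ is a supermartingale.

\smallskip
$(3)$ Let $k\ge0$ be non-increasing on $[0,1]$, constant near $0$, and $1$-Lipschitz in $\log p$. Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(p)=p^{-1}\int_0^pk$. For $v\ne z$ the drift of $\Psi(p_{vz})$ is
\[
\sum_wr_wp_{vw}p_{wz}\,k(p_{vz})-(r_v+r_z)\,p_{vz}\Psi'(p_{vz}),
\]
and $k\le\Psi'\le k+1$.

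\smallskip
In $(4)$ and $(5)$, assume that $r_v\ge\eps$ on $I$ during $[t_1,t_1+T]$, and integrate over this interval.

\smallskip
$(4)$ $\E\int(\mathcal Q_0+\mathcal Q_1+\mathcal Q_2)\,dt\le C_\eps\,\E Z_{t_1}$.

\smallskip
$(5)$ For $k(p)=\min(\log(1/p),N)$,
\begin{multline*}
\E\int\sum_{w\in I}\sum_{v,z}p_{wv}p_{wz}|x_v-x_z|^2\Big(k(p_{vz})-\max\big(k(p_{wv}),k(p_{wz})\big)\Big)_+dt\\
\le C_\eps(N+T)\,\E Z_{t_1}.
\end{multline*}
\end{prop}

\begin{remark}
Part $(5)$ says that two steps of the chain $p$ cannot spread much more than one step does. This will force $F$ to overlap with $p^2$, so that $\mathcal Q_2$ is large. By $(4)$, that costs energy.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
$(0)$ Each $\zeta_v$ is a time-changed hyperbolic Brownian motion, so it has a real limit. Products of bounded harmonic functions of the $\zeta_v$ are martingales, and this identifies the joint law.

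For the other parts we need the equation for $S$. Let $J_w$ be the projection on port $w$. Since $G$ is holomorphic in the $\zeta_w$, It\^o's formula shows that port $w$ contributes to $dS$ the term
\begin{multline*}
SJ_wS\,dB_w-J_w\,d\bar B_w-i(J_wS+SJ_w)\im dB_w\\
+r_w\Big(\big(\tfrac12S_{ww}-\tfrac34\big)(J_wS+SJ_w)+\big(1-\tfrac12S_{ww}\big)J_w\Big)dt .
\end{multline*}
Multiply $S$ on both sides by $\operatorname{diag}(e^{i\im B_w})$, and multiply $dB_w$ by $e^{-2i\im B_w}$. This affects none of the quantities in the proposition, and it gives the \emph{flow equation}
\begin{equation}\label{eq:flow}
dS=\sum_w\Big(SJ_wS\,dB_w-J_w\,d\bar B_w-\tfrac12r_w(J_wS+SJ_w)\,dt\Big).
\end{equation}
Consequently
\begin{equation}\label{eq:F}
dF=\sum_w\Big(FJ_wS\,dB_w+S^*J_wF\,d\bar B_w+r_w\big(b_wS^*J_wS-\tfrac12J_wF-\tfrac12FJ_w\big)dt\Big).
\end{equation}

$(3)$ For $v\ne z$, the martingale part of $S_{vz}$ is conformal, with rate $\sum_wr_wp_{vw}p_{wz}$. Also $\Psi'+p\Psi''=k$. This gives the drift. The bound on $\Psi'$ follows from $\int_0^1\log(1/s)\,ds=1$.

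\smallskip
$(1)$ By $(3)$ with $k=1$, the drift of $Z(f)$ is $-\sum_vr_v|\sum_wp_{vw}(f(x_w)-f(x_v))|^2$. By \eqref{eq:F}, the martingale part of $Z=-\tr XF$ is $-2\re\sum_w(SXF)_{ww}dB_w$. Since $(SF)_{ww}=0$, we may replace $X$ by $X-x_w$ here. Cauchy--Schwarz bounds the coefficient by $m_2(w)$. The same computation applies to any $f$. The last assertion follows from $(0)$ and Fatou's lemma.

\smallskip
$(2)$ By \eqref{eq:flow}, the drift of $\tau_v$ is at most $-r_v\tau_v^2$, and its quadratic variation has rate at least $2r_v(1-\tau_v)\tau_v^2$. So the drift of $\tau_v^{1/2}$ is at most $-r_v\tau_v^{1/2}/4$.

\smallskip
$(4)$ The bound for $\mathcal Q_0$ follows from $(1)$. By \eqref{eq:F},
\[
db_v=2\re\sum_wF_{vw}S_{wv}\,dB_w+\Big(\sum_wr_wp_{vw}b_w-r_vb_v\Big)dt .
\]
So the drift of $\mathcal Q_0$ is at least $2\eps\mathcal Q_1-4\mathcal Q_0$.

Next put $A_{vz}=F_{vz}S_{zv}$ for $v,z\in I$, so that $\mathcal Q_1=\|A\|_2^2$. The coefficient of $d\bar B_w$ in $dA_{vz}$ is $\bar S_{wv}F_{wz}S_{zv}-\delta_{vz}\delta_{vw}b_v$. The drift of $A_{vz}$ is
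\[
\sum_wr_wp_{vw}A_{wz}-(r_v+r_z)A_{vz}+\big(S^*\operatorname{diag}(r_wb_w)S\big)_{vz}S_{zv}-\delta_{vz}r_vb_vS_{vv}.
\]
Its Hilbert--Schmidt norm is at most $3\mathcal Q_1^{1/2}+2\mathcal Q_0^{1/2}$. Hence the drift of $\mathcal Q_1$ is at least $\eps\mathcal Q_2/2-C(\mathcal Q_0+\mathcal Q_1)$. Integrate the two drift inequalities and use $\mathcal Q_0,\mathcal Q_1\le2Z$.

\smallskip
$(5)$ Apply $(3)$ to $\mathcal H=\sum_{v,z}|x_v-x_z|^2\Psi(p_{vz})$, which satisfies $0\le\mathcal H\le2NZ$. Fix $w$. Write $k_v=k(p_{wv})$, $k^*=\max(k_v,k_z)$ and $d_v=x_v-x_w$. The kernel
\[
N-k^*=\int_0^N1_{k_v\le s}1_{k_z\le s}\,ds
\]
is positive semidefinite. Therefore
\[
\sum_{v,z}p_{wv}p_{wz}|d_v-d_z|^2k^*\ge2\sum_vp_{wv}|d_v|^2k_v-2N|b_w|^2 .
\]
So the drift of $\mathcal H$ is at least
\[
\sum_{w,v,z}r_wp_{wv}p_{wz}|x_v-x_z|^2\big(k(p_{vz})-k^*\big)-2N\sum_wr_w|b_w|^2-4Z .
\]
Since $(k^*-k(p_{vz}))_+\le p_{vz}/p_{wv}+p_{vz}/p_{wz}$, the negative terms in the first sum total at most $4Z$. Integrate and use $(1)$.
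\end{proof}

\section{Main Estimates.}\label{sec:main}
In this section $H$ has nearest-neighbor hopping blocks that are i.i.d.\ with norm at most $3$. Independently of them, the diagonal blocks together with their ports are i.i.d., and the diagonal blocks have a density. Each site has at most $e^n$ ports, and
\[
\gamma/2\le\Gamma_x:=\sum_{x_v=x}y_vy_v^t\le2\gamma,\qquad\gamma\le n^{-4}.
\]
All lengths are assumed to be at most $e^{n/100}$. Put $d=\lceil\gamma^{-2}\rceil$ and $L_0=\lceil\gamma^{-20}\rceil$. We assume that for some $\sigma_0\in[1,n]$,
\begin{equation}\label{eq:hyp}
\E Z\le\sigma_0L^2\quad\text{in every square of side $L\ge L_0$ with all ports open.}
\end{equation}

The \emph{wall} of a tile is the set of its sites within distance $d$ of its boundary. Let $Z_{\rm tile}$ be the energy of a single tile of side $L$ in which exactly the ports outside the wall are closed. The \emph{conductance at scale $L$} is
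\[
\sigma(L)=L^{-2}\,\E Z_{\rm tile}.
\]
By Proposition~\ref{prop:flow}$(1)$, $\sigma(L)\le\sigma_0$ for $L\ge L_0$.

\begin{prop}\label{prop:main}
$(1)$ There is an absolute constant $C$ such that, if $L\ge L_0$, $n^{-20}\le\sigma\le n$ and $\sigma(L)\le\sigma$, then
\[
\sigma(L')\le\sigma/2\qquad\text{for }L'=L\lceil n^Ce^{C\sigma}\rceil .
\]

$(2)$ Let $L\ge L_0$ and $\sigma(L)\le n^{-20}$. Let $R,B,i,j$ be as in Theorem C, and put $\eta=R^{-40}$. With all ports closed,
\[
\pr\{|G_B(E+i\eta;i,j)|>e^{-n}\}\le2^{-n}.
\]
\end{prop}

We first record that open regions absorb waves. Let $\psi=Gy_v$, let $x_v$ belong to a set $A$, and suppose that all ports at distance $1,\dots,d'$ from $A$ are open. Let $\phi_k$ be the absorption $\sum\eta_w|y_w\cdot\psi|^2$ at distance greater than $k$ from $A$. It equals the flux between layers $k$ and $k+1$. Hence $\phi_k\le C\gamma^{-1}(\phi_{k-1}-\phi_{k+1})$, and
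\begin{equation}\label{eq:screen}
\phi_k\le Ce^{-c\gamma k},\qquad k<d'.
\end{equation}
The same holds at complex energy. For $d'\ge d/4$ the resulting errors are $e^{-c/\gamma}$, and we neglect them.

\begin{lemma}\label{lem:tile}
Take a union of tiles of side $L\ge L_0$ with exactly the ports outside the walls closed. Then $p_{vw}$ is negligible for $|x_v-x_w|>3L$, and for each tile
\[
\sum_{x_v\in\text{tile}}m_2(v)\le2Z_{\rm tile}+n^{-21}L^2,\qquad\E Z_{\rm tile}^2\le n^3L^4 .
\]
The variables $Z_{\rm tile}$ are independent.
\end{lemma}

\begin{proof}
Consider a port farther than $d/2$ from the boundary of its tile. By \eqref{eq:screen} and the resolvent identity, its column of $S$ is the same as in the isolated tile, up to a negligible error. The other ports have jumps of length at most $d$. They contribute at most $CnLd^3$, because the columns of $S-1$ belonging to one site have rank at most $n$. This proves everything except the second moment bound.

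For that bound, start with all ports of the tile open. By \eqref{eq:screen}, $Z$ is then a sum of $L^2$ terms of size $Cnd^2$ with dependence range $Cd$. Together with \eqref{eq:hyp}, this gives $\E Z^2\le Cn^2L^4$. Now close the ports outside the wall at rate $1$. The quadratic variation of $Z$ grows at rate at most $CL^2\min(Z,L^2\sum'\tau_v^{1/2})$. By Proposition~\ref{prop:flow}$(2)$, $\E\sum'\tau_v^{1/2}\le e^{2n-t/4}$. So the total quadratic variation has mean at most $Cn^2L^4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}$(1)$]
Let $\Lambda$ be a square of side $L'$, tiled and prepared as in Lemma~\ref{lem:tile}. Let $I$ consist of the open ports outside the wall of $\Lambda$ itself. Closing $I$ produces the system that defines $\sigma(L')$. Write
\[
\langle\cdot\rangle=|\Lambda|^{-1}\E,\qquad\bar\sigma=1+\sigma .
\]
At all times $\langle Z\rangle\le2\sigma$. Suppose, for a contradiction, that $\langle Z\rangle>\sigma/2$ at all times.

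\smallskip
\emph{Step 1. Choice of the rates.} We close quickly those ports whose jumps are short. Start at time $-8n$, and put
\[
\ell=\ell_t=Le^{\max(t,0)/16},\qquad q_v=\sum_wp_{vw}\min\big(|x_v-x_w|^2/\ell^2,1\big).
\]
For $v\in I$ take $r_v=1$ if $q_v\le\eps$, take $r_v=\eps$ if $q_v\ge2\eps$, and interpolate linearly. Here $\eps=n^{-4}$ for $t<0$, and $\eps$ is a small absolute constant for $t\ge0$. We use these rates up to time $t_1+T$, where
\[
t_1=201\log n,\qquad T=A(\sigma+\log n),
\]
and $A$ is a large constant. Choose $C$ in the statement so that $\ell\le n^{-30}L'$ throughout.

For $t\ge200\log n$ we claim that
\begin{equation}\label{eq:apriori}
\Big\langle\sum_vm_4(v)\Big\rangle\le C\sigma\ell^2,\qquad\Big\langle{\sum}'\tau_v^{1/2}\Big\rangle\le\frac{C\sigma}{\ell^2},\qquad\Big\langle\sum_\square\Big(\sum_{x_v\in\square}q_v\Big)^2\Big\rangle\le\frac{C\sigma\bar\sigma}{\ell^2}.
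\end{equation}
Here $\square$ runs over a grid of squares of side $\ell$.

By Proposition~\ref{prop:flow}$(3)$ with $k=1$, the drift of $\sum m_4$ is at most $14\sum r_vm_1(v)m_3(v)$. Always $m_1m_3\le m_4$. If $q_v\le2\eps$, then $m_1\le\ell(2\eps)^{1/2}+(2\eps)^{3/4}m_4^{1/4}$. So the drift is at most $C\sqrt\eps\,(\sum m_4+\ell^2Z)$. Gronwall's inequality gives the first bound in \eqref{eq:apriori}, in fact at all times.

At most $2Z/(\eps\ell^2)$ ports have $q_v>\eps$. So the drift of $\sum'\tau_v^{1/2}$ is at most $-\frac14\sum'\tau_v^{1/2}+Z/(\eps\ell^2)$. This gives the bound $Cn^4\sigma/L^2$ at $t=0$, and then the second bound in \eqref{eq:apriori}.

For the third, fix $t$. Put $f_\square(x)=\chi(x)\big((x-x_\square)/\ell,\,1\big)\in\R^3$, where $x_\square$ is the center of $\square$ and $\chi$ is a Lipschitz cutoff equal to $1$ on $3\square$ and to $0$ off $5\square$. Then $\sum_{x_v\in\square}q_v\le CZ(f_\square)$. Since $\ell\ge n^{12}L$, Lemma~\ref{lem:tile} gives $\E Z(f_\square)^2\le C\sigma\bar\sigma$ at the initial time. By Proposition~\ref{prop:flow}$(1)$, the later increase of $\sum_\square\langle Z(f_\square)^2\rangle$ is at most
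\[
C\ell^{-4}\int_{-8n}^t\Big\langle\sum m_4\Big\rangle ds\le C\sigma/\ell^2 .
\]

\smallskip
\emph{Step 2. Exceptional pairs.} Call a pair $v\ne w$ \emph{$(K,\delta)$-exceptional} if one of the two ports is not in $I$, or $|x_v-x_w|>K\ell$, or $p_{vw}<\delta/\bar\sigma$. We claim that for each $\theta>0$ there are $K,\delta$ such that, for $t\ge t_1$,
\begin{equation}\label{eq:exc}
\Big\langle\sum_{\text{exceptional}}p_{vw}\big(|x_v-x_w|^2+\ell^21_{v\in I}\big)\Big\rangle\le\theta\sigma .
\end{equation}

The pairs longer than $K\ell$ contribute at most $C\sigma/K^2$. Fix $K$ accordingly, and consider the shorter pairs. Call $v\in I$ \emph{active} if $q_v>\eps$ for at least one unit of time during $[t-s,t]$. By Proposition~\ref{prop:flow}$(2)$ and \eqref{eq:apriori}, the inactive ports of $I$ satisfy $\langle\sum\tau_v\rangle\le Ce^{-s/8}\sigma/\ell^2$. So for a large constant $s$ we may discard the pairs that contain an inactive port.

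Let $N_\square$ be the number of active ports in $\square$. Integrating the third bound in \eqref{eq:apriori} over $[t-s,t]$ gives $\langle\sum_\square N_\square^2\rangle\le C_s\sigma\bar\sigma/\ell^2$. Hence the active pairs with $p_{vw}<\delta/\bar\sigma$ contribute at most $C_{s,K}\delta\sigma$.

The remaining exceptional pairs contain a port in the wall of $\Lambda$. They contribute at most $CK^2\ell^2\langle\sum(N_\square+\sum_{x_v\in\square}q_v)\rangle$, summed over the squares within distance $2K\ell$ of that wall. These squares form a fraction $O(Kn^{-30})$ of all squares. By Cauchy--Schwarz the contribution is $o(\sigma)$. This proves \eqref{eq:exc}.

\smallskip
\emph{Step 3. There are many triangles.} Let $[\![\,\cdot\,]\!]$ be the average of $\langle\cdot\rangle$ over $[t_1,t_1+T]$. By Proposition~\ref{prop:flow}$(4)$,
\begin{equation}\label{eq:Qsmall}
[\![\mathcal Q_0+\mathcal Q_1+\mathcal Q_2]\!]\le C\sigma/T .
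\end{equation}
By \eqref{eq:exc}, $\langle\sum'm_2\rangle\ge\sigma/2$. From $m_2\le m_1^{2/3}m_4^{1/3}$ and $m_1^2\le\tau m_2$ we get
\[
m_2\le(m_1^2)^{1/6}\,m_2^{1/6}\,(\tau^{1/2})^{1/3}\,m_4^{1/3}.
\]
H\"older's inequality and \eqref{eq:apriori} then give $\langle\sum'm_1^2\rangle\ge c\sigma$. Put
\[
\Delta=|x_v-x_w||x_z-x_w|-(x_v-x_w)\cdot(x_z-x_w).
\]
Then $0\le\Delta\le2|x_v-x_w||x_z-x_w|$ and $\Delta\le|x_v-x_z|^2$. Moreover,
\[
\Big[\!\!\Big[\sum_{w\in I}\sum_{v,z}p_{wv}p_{wz}\Delta\Big]\!\!\Big]=\Big[\!\!\Big[{\sum}'m_1^2-\mathcal Q_0\Big]\!\!\Big]\ge c\sigma .
\]

We remove two classes of triples from this sum. Those in which $(w,v)$ or $(w,z)$ is exceptional contribute at most $C\sqrt\theta\,\sigma$, by Cauchy--Schwarz. Choose $\theta$ small; this fixes $K$. In the other triples $p_{wv},p_{wz}\ge n^{-2}$. By Proposition~\ref{prop:flow}$(5)$ with $N=3\log n$, those with $p_{vz}<\delta_1\min(p_{wv},p_{wz})$ contribute at most $C\sigma/\log(1/\delta_1)$. Choose $\delta_1$ small.

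In what remains we may assume $p_{wv}\le p_{wz}$, by symmetry. One more application of Cauchy--Schwarz gives
\begin{equation}\label{eq:signal}
[\![\mathcal T]\!]\ge c\sigma,\qquad\mathcal T={\sum}'\min(p_{vw},p_{vz}/\delta_1)\,p_{wz}|x_w-x_z|^2 .
\end{equation}
The sum is over $w,z\ne v$ with $x_w$ and $x_z$ within distance $2K\ell$ of $x_v$.

\smallskip
\emph{Step 4. Two steps rarely leave the support of one step.} For $v\in I$ put
\[
O_v=\{v\}\cup\{z\in I:p_{vz}\ge\delta_2/\bar\sigma\},\qquad\mathcal L={\sum_{v\ne w}}'\ \sum_{z\notin O_v}p_{vw}p_{wz}.
\]
Apply Proposition~\ref{prop:flow}$(3)$ to $\ell^2\sum'_{v\ne z}\Psi(p_{vz})$, with
\[
N=\log(1/\delta_2),\qquad k(p)=\min\big(\log_+(1/(\bar\sigma p)),N\big).
\]
Take a new $\theta$, and the corresponding $\delta$ from Step 2. On non-exceptional pairs $k\le\log(1/\delta)$. So \eqref{eq:apriori} and \eqref{eq:exc} bound the negative part of the drift, in mean, by $C\sigma(1+\log(1/\delta)+\theta N)$. The functional itself has mean at most $CN\sigma$. For $z\in I\setminus O_v$ we have $k(p_{vz})=N$, while the terms of $\mathcal L$ with $z\notin I$ are covered by \eqref{eq:exc}. Therefore
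\begin{equation}\label{eq:leak}
[\![\ell^2\mathcal L]\!]\le C\sigma\Big(\frac1T+\theta+\frac{1+\log(1/\delta)}N\Big).
\end{equation}
By choosing $\theta$ and then $\delta_2$, we make this an arbitrarily small multiple of $\sigma$.

\smallskip
\emph{Step 5. Conclusion.} Fix $v\in I$ and $s\in(0,1)$. Among the ports of $I\setminus\{v\}$ within distance $2K\ell$ of $x_v$, let $U$ be those $w$ with $p_{vw}>s$, and let $U'$ be those $z$ with $p_{vz}>\delta_1s$. Put
\[
Y=1_U[X,S]1_{U'}=1_USF1_{U'} .
\]
Then $\|Y\|\le CK\ell$ and $\mathcal T=\sum_v\int_0^1\|Y\|_2^2\,ds$. Insert $1_{O_v}+1_{O_v^c}$ between $S$ and $F$, and take the scalar product with $Y$. This yields
\[
\|Y\|_2^2\le\|1_{O_v}F1_{U'}\|_2^2+CK\ell\,\|1_US1_{O_v^c}\|_2\,\|F1_{U'}\|_2 .
\]
Summing over $v$ and integrating over $s$,
\[
\mathcal T\le\delta_1^{-1}\big(\mathcal Q_1+\bar\sigma\mathcal Q_2/\delta_2\big)+CK\big(\ell^2\mathcal L\,Z/\delta_1\big)^{1/2}.
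\]
By \eqref{eq:leak}, we can fix $\delta_2$ so that the last term accounts for at most half of the lower bound \eqref{eq:signal}. Then \eqref{eq:Qsmall} gives $c\sigma\le C\bar\sigma\sigma/T$, with constants independent of $A$. This is false for large $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}$(2)$]
We use a dimension-free moment bound; compare \cite{AENSS,OA}. If $f$ is holomorphic in a polydisc and $\re f\ge0$, then the mean of $|f|^{1/2}$ over the torus is at most $\sqrt2\,|f(0)|^{1/2}$. Apply this to the quadratic form of a matrix function $M$ with $M+M^*\ge0$. Then polarize, and average over Gaussian test vectors. The result is
\begin{equation}\label{eq:weak}
\E\|AMA'\|_2^{1/2}\le C\big(\|A\|_2\|A'\|_2\|M(0)\|\big)^{1/2}.
\end{equation}
Under the Cayley transform, closing ports means passing from the center of the polydisc to a uniform point of the torus. Taking $M=-iG$, we find that $\|G\|_2\le R^6$ with probability at least $1-1/R$. This holds at both $E$ and $E+i\eta$, whichever ports are closed. On this event the matrices $S$ at the two energies differ by at most $R^{-20}$. At $E+i\eta$ the matrix $S$ is a contraction.

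Consider the operator on one of the annuli $B\cap(Q_{kn+n}\setminus Q_{kn})$, $1\le k\le n$. For $0\le j\le n$, let ring $j$ consist of the walls along $\partial Q_{kn+j}$. First close all ports outside the rings. Then close rings $1,\dots,n-1$ in turn.

Just before ring $j$ is closed, Lemma~\ref{lem:tile} and Proposition~\ref{prop:flow}$(1)$ give $\E Z\le Cn^{-17}L^2$. So the block of $S$ between rings $j$ and $j+1$ satisfies $\|S_{j,j+1}\|_2\le n^{-6}$ at $E+i\eta$, except with probability $Cn^{-5}$. The same holds initially for $S_{01}$. By the resolvent identity, closing ring $j$ replaces $S_{0,j+1}$ with
\[
S_{0,j+1}+S_{0j}\,U(1-S_{jj}U)^{-1}S_{j,j+1},
\]
where $U$ is diagonal with independent uniform phases. The first term is negligible by \eqref{eq:screen}. The middle factor of the second term is a block of $\left(\begin{smallmatrix}1&-U\\-S_{jj}&1\end{smallmatrix}\right)^{-1}$. By \eqref{eq:weak}, the second term is therefore at most $n^4\|S_{0j}\|_2\|S_{j,j+1}\|_2$, except with probability $Cn^{-2}$.

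Hence, with probability $1-o(1)$, we end with $\|S_{0n}\|_2\le n^{-n}$. The Green function between rings $0$ and $n$ is then at most $n^{-n}/\gamma$. Close these two rings one at a time. By the resolvent identity and $\|G\|\le1/\eta$, this multiplies the bound by at most $e^{Cn}$, with probability $1-o(1)$.

The $n$ annuli are independent. So, except with probability $2^{-n}$, in at least one of them the Green function between the two boundaries is at most $e^{Cn}n^{-n}$. Applying the resolvent identity at these two boundaries gives $|G_B(E+i\eta;i,j)|\le C\eta^{-2}e^{Cn}n^{-n}\le e^{-n}$.
\end{proof}

\section{Conductance at Polynomial Scales.}\label{sec:poly}
We return to Gaussian hopping, with $\lambda$ small and fixed. For a block law $\nu$ put
\[
\mathsf E(\nu,\gamma)=2\gamma^2\,\E_\nu\sum_x|x|^2\,\|1_0G_\Lambda(E+i\gamma)1_x\|_2^2,\qquad\Lambda=[-\gamma^{-2},\gamma^{-2}]^2,
\]
where $1_x$ is the projection on the block at $x$. Theorem B requires $\gamma\ll1/n$, so we need a bound slightly below the scale of the standard local law.

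\begin{prop}\label{prop:poly}
There is $a=a(\kappa)>0$ such that $\mathsf E(\nu,n^{-1-a})\le10\lambda^2n$ whenever $\nu=\hat\nu*\mu^\circ$ and $\frac12\le d\hat\nu/d\mu^\circ\le2$.
\end{prop}

We use the characteristic flow of \cite{vSW,YY}. Operator norm bounds for resolvent blocks along this flow also appear in \cite{LY}.

\begin{proof}
By \eqref{eq:screen}, we may work on a torus of side $n^{10}$ and ignore terms that wind around it. Bounds on random quantities below hold with probability $1-O(n^{-k})$ for every $k$.

Let $\mathsf S_{xx}=1$, let $\mathsf S_{xy}=\lambda^2$ for neighbors, and put $s=1+4\lambda^2$. For $z$ in the upper half-plane near $E$, let $m$ solve $1+zm+sm^2=0$ with $\im m>0$. Let $H_t$, $0\le t\le1$, be the matrix Brownian motion for which $H_1$ is the Gaussian model. Put
\begin{gather*}
z_t=z+(1-t)sm,\qquad\eta_t=\im z_t,\qquad G=(H_t-z_t)^{-1},\\
\mathsf d=n^{-1}+\max_{i,j}|G_{ij}-m\delta_{ij}|,\qquad\Theta_{xy}=n^{-1}\|1_xG1_y\|_2^2 .
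\end{gather*}
Then $G=m$ at $t=0$, and
\begin{equation}\label{eq:char}
dG=-G\,dH\,G+G\mathcal EG\,dt,\qquad\mathcal E\,dt=dH\,G\,dH-sm\,dt .
\end{equation}
The matrix $\mathcal E$ has nearest-neighbor range, and $\|\mathcal E\|\le C\mathsf d$.

\smallskip
\emph{Step 1. The range $\eta_t\ge cn^{-b}$, with $b$ small.} The martingale parts of $G_{ij}$ and $\Theta_{xy}$ have quadratic variation at most $Cn^{-1}\eta_t^{-C}$. The drift of $G_{ij}$ is $O(\mathsf d/\eta_t)$ as long as $\mathsf d\le1$. The drift of $\Theta$ is $\Theta\mathsf S\Theta+O(\mathsf d\eta_t^{-C})$ entrywise, and the rows of $\Theta$ sum to $O(1/\eta_t)$. For small $b$, Gronwall's inequality gives
\[
\mathsf d\le n^{-1/3},\qquad\Theta_{xy}=|m|^2(1-t|m|^2\mathsf S)^{-1}_{xy}+O(n^{-1/4})\le C_\lambda\log n .
\]
The last bound is that of the Green function of a planar random walk.

Put $A=1_xG1_x$. Since $1_xGG^*1_x=\im A/\eta_t$, the matrix variance of the martingale part of $A$ grows at rate at most $C\|A\|\max\Theta/\eta_t$. Stop when $\|A\|=n^{b/8}$, and apply the matrix Freedman inequality \cite{Tr}. This shows that $\|A\|\le n^{b/8}$.

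\smallskip
\emph{Step 2. Smaller scales.} Take $a=b/4$ and $z=E+in^{-1-a}$. A Gaussian density ratio in $[\frac12,2]$ is generated by a F\"ollmer drift \cite{Fo} of size $C(1-t)^{-1/2}$ in standard coordinates. So $\hat\nu$ and $\mu^\circ$ can be coupled at distance $Cn^{-1/2}$. Identify $\mu^\circ$ with the law of a diagonal block of $H_{1/2}$, and add the coupling correction to $H_t$ at time $t_0=1-n^{-b}$. Then $H_1$ has block law $\nu$, and \eqref{eq:char} holds for $t\ne t_0$.

Fix $t\ge t_0$ and put $G(y)=(H_t-\re z_t-iy)^{-1}$. By Step 1 and scaling, $\|1_xG(n^{-b})1_x\|\le Cn^{b/8}$. The operator $y\im G(y)$ increases with $y$, and $|G(y)|\le C\int_y^\infty\im G(y')\,dy'/y'$. Hence
\[
\|1_x|G(y)|1_x\|\le n^{1-b/2},\qquad y\ge n^{-1-a}.
\]
If the diagonal entries of $G(y')$ are bounded for all $y'\ge y$, it follows that
\begin{equation}\label{eq:T}
n^{-1}\sum_{i\in x}|G_{ij}(y)|^2\le n^{-1}\|1_x|G(y)|1_x\|\,|G(y)|_{jj}\le n^{-b/3}.
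\end{equation}

Now follow the proof of the weak local law in \cite{EKYY}, using \eqref{eq:T} in place of Ward's identity. The large deviation bounds for one row remain valid, because only one diagonal block is involved and its law is at most twice a Gaussian law. In the bulk, $(1-tm^2\mathsf S)^{-1}$ is bounded on $\ell^\infty$ by a Neumann series in $\lambda$. So the Schur complement formulas give $\mathsf d\le n^{o(1)}(n^{-b/6}+\mathsf d^2)$ whenever $\mathsf d\le n^{-b/10}$. By continuity in $y$, we get $\mathsf d\le n^{-b/8}$ at $z_t$.

\smallskip
\emph{Step 3. The second moment.} Put
\[
\varrho_y=\sum_x\Theta_{yx},\qquad\beta_y=\sum_x\Theta_{yx}(x-y),\qquad e_y=\sum_x\Theta_{yx}|x-y|^2 .
\]
By Ward's identity, $\varrho_y=(\im m+O(\mathsf d))/\eta_t$. By translation invariance, the term $\Theta\mathsf S\Theta$ contributes to $\frac d{dt}\E e_0$ the amount
\[
\sum_y\mathsf S_{0y}\,\E\big[e_0\varrho_y+e_y\varrho_0+|y|^2\varrho_0\varrho_y-2y\cdot(\beta_0\varrho_y-\beta_y\varrho_0)-2\beta_0\cdot\beta_y\big].
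\]
The last term is non-positive, since $\mathsf S\ge0$. The term linear in $\beta$ vanishes when $\varrho$ is replaced by $\im m/\eta_t$.

There are two other drift terms. Let $X$ be the position operator, and let $1_N$ project on the origin and its neighbors. The term with $\mathcal E$ is at most $C\mathsf d(n\eta_t)^{-1}\|XG1_N\|_2^2$, by $G^*G=\im G/\eta_t$. The crossed pairing in It\^o's formula is at most $Cn^{-2}\|1_NG^*G1_N\|\,\|XG1_N\|_2^2$, which obeys the same bound. Since $\dot\eta_t=-s\im m$, we obtain
\[
\frac d{dt}\big(\eta_t^2\,\E e_0\big)\le4\lambda^2+Cn^{-b/8}\big(\eta_t\,\E e_0+1\big).
\]
The correction at $t_0$ changes $\E e_0$ by $O(n^{-1/2+Cb})$. Thus $\eta_1^2\,\E e_0\le4\lambda^2+o(1)$, and the proposition follows.
\end{proof}

\section{Proof of Theorem B.}
\emph{The measures.} Fix an integer $q\ge4(K+2)/a$, and put $v_0=(4q^2)^{-1}$. Take $C_0\ge2$ from Proposition~\ref{prop:quad}. For each $\gamma$, let $D$ be the largest integer with $C_0^D\le\gamma^{-a/4}$, and write $\cD=\cD_D$. Since $n\gamma\le\gamma^{a/2}$, the measure $\gamma\cD$ has total variation at most $\gamma^{a/4}$. Choose $\rho$, depending only on $C_0,a,K$, so that $\rho^D\le\gamma^{K+4}$. Let $\delta$ be the corresponding constant in Proposition~\ref{prop:quad}.

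Expand $\mu^\circ*e^{-\gamma\cD}$. Discard the terms of order greater than $q$, and the event that some $|h|$ exceeds $2$. Each remaining term is a multiple of $\mu^\circ$ convolved with the law of some $X=\sum_{k\le q}v_kh_kh_k^t$, where $|v_k|\le v_0$. The $q$-th moment of its density with respect to $\mu^\circ$ is
\[
\E\exp\Big(n\sum_{k<l\le q}\tr X_kX_l\Big),
\]
with independent copies $X_k$. By H\"older's inequality this is at most
\[
\E\big[1_{|h|\le2}\exp\big(q^4v_0^2\,n(h\cdot h')^2\big)\big]\le2 .
\]
So the density of the truncated series is within $C\gamma^{a/4}$ of $1$ in $L^q(\mu^\circ)$. Clip it to $[\frac23,\frac43]$ and normalize; this defines $\hat\mu_\gamma$. Part $(1)$ holds. If $c$ is small, then also
\begin{equation}\label{eq:TV}
\|\mu_\gamma-\mu*e^{-\gamma\cD}\|_{TV}\le\gamma^{K+1}.
\end{equation}

\smallskip
\emph{The environment of a block.} We exchange the two laws in part $(2)$ at one site $x$ at a time. Let $G'$ be the Green function with $x$ removed, and let $\lambda T$ be the hopping from $x$ to its neighbors. Add a real symmetric matrix $X$ to $V_x$. By the Schur complement formula,
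\[
G_\Lambda(i,j)=u_0+u'\cdot(V_x-E+\Sigma)^{-1}u,\qquad\Sigma=X-i\eta-\lambda^2TG'T^t .
\]
Outside an event of probability $e^{-cn}$ we have $\|T\|\le6$. Then $|u_0|,|u|,|u'|\le1/\eta$, provided $\lambda\le1/6$.

We claim that $\lambda^2TG'T^t$ is $\delta/4$-small with probability $1-e^{-cn}$, if $\lambda_0$ is small. By part $(1)$, at the cost of a factor $16$ we may assume that each neighbor $y$ of $x$ carries an independent GOE summand $V_y$. The restriction of $G'$ to the neighbors is then $A^{-1}$, where $A=\bigoplus V_y+\Sigma'$, and $\Sigma'$ is independent of the $V_y$ with $\im\Sigma'\le0$.

For fixed $\eps>0$ put $\mathsf G=(A-i\eps)^{-1}$ and $g_y=n^{-1}\tr1_y\mathsf G$. Given $\Sigma'$, Gaussian concentration makes $g_y$ deterministic up to $o(1)$, with failure probability at most $e^{-n}$. Integration by parts gives
\[
\E g_y^2=-n^{-1}\E\tr V_y1_y\mathsf G1_y+o(1).
\]
Since $\eps\|\mathsf G\|_2^2\le n\sum|g_y|$, we get $\sum|g_y|^2\le C(\sum|g_y|/\eps)^{1/2}+o(1)$. Hence $\sum|g_y|\le C\eps^{-1/3}$. The number of singular values of $A$ below $\eps$ is at most $4\eps^2\|\mathsf G\|_2^2\le C\eps^{2/3}n$. Choosing $\eps$ and then $\lambda_0$ proves the claim.

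Next let $X=\omega\sum\zeta_kh_kh_k^t$ have law $\nu_s$ with $s\le\gamma$. The Poisson sum $\Xi=\sum\min(1,\omega|\zeta_k||h_k|^2)$ satisfies
\[
\log\E e^\Xi\le C\gamma n\log(1/\omega)\le Cn^{1-a}.
\]
The matrix $X$ is the sum of a matrix of rank at most $\Xi$ and one of trace norm at most $\Xi$. So $X$ is also $\delta/4$-small with probability $1-e^{-cn}$.

\smallskip
\emph{Interpolation.} Let $\cD'$ correspond to $\gamma'$; it is absent if $\gamma'=0$. By \eqref{eq:TV}, it is enough to compare the two ends of the path
\[
\mu*\nu_{\theta(\gamma-\gamma')}*e^{-\theta\gamma\cD-(1-\theta)\gamma'\cD'},\qquad0\le\theta\le1 .
\]
The $\theta$-derivative is the same measure convolved with $\gamma(\cC-\cD)-\gamma'(\cC-\cD')$. The last factor of the path has total variation at most $2$. Up to a part of variation $e^{-n}$, it is supported on matrices of rank at most $\delta n/4$. Absorb the last two factors into $\Sigma$. Then $\Sigma$ is $\delta$-small outside a set of total variation $e^{-cn}$.

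Off that set, Proposition~\ref{prop:quad} bounds the derivative of $\E|G_\Lambda(i,j)|^2$ by $C\eta^{-14}(\gamma^{K+1}+e^{-cn})$. On that set, use $|G_\Lambda(i,j)|\le1/\eta$, and the bound $C\eta^{-4}$ on the second $v$-derivative under $\vartheta_v$. This gives $Cn\eta^{-4}$. None of the constants $c$ depends on $\lambda\le\lambda_0$. Take the constant $c$ in the theorem small enough and sum over the sites. This proves part $(2)$. \qed

\section{Proofs of Theorems C and A.}
\begin{proof}[Proof of Theorem C]
Take $a$ from Proposition~\ref{prop:poly}, and apply Theorem B with a large absolute constant $K$. All lengths and inverse absorptions below are at most $e^{C\lambda^2n}$. We take $\lambda_0$ so small that they lie in the range of Theorem B, and that errors $e^{-cn}$ with absolute $c$ are negligible.

Attach to each site a Poisson number of ports $y_k=\sqrt\omega\,h_k$, with mean $\gamma n/\omega$. Closing them adds a matrix with law $\nu_\gamma$. Also $\E\|\Gamma_x-\gamma\|_2^2\le3\gamma n\omega$. So leaving them open is the same as replacing $E$ by $E+i\gamma$, up to a negligible error. By \eqref{eq:screen}, a square with all ports open, side at least $\gamma^{-20}$ and block law $\nu$ has mean energy $\mathsf E(\nu,\gamma)+O(\gamma)$ per site.

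Put $\gamma_0=n^{-1-a}$ and $\gamma_{k+1}=\gamma_k^2$. Split the ports for $\gamma_k$ into independent families for $\gamma_{k+1}$ and $\gamma_k-\gamma_{k+1}$, and close the second family. Theorem B and Proposition~\ref{prop:flow}$(1)$ give
\[
\mathsf E(\mu_{\gamma_{k+1}},\gamma_{k+1})\le\mathsf E(\mu_{\gamma_k}*\nu_{\gamma_k-\gamma_{k+1}},\gamma_{k+1})+\gamma_k\le\mathsf E(\mu_{\gamma_k},\gamma_k)+C\gamma_k .
\]
Let $\gamma$ be the first $\gamma_k$ below $e^{-\lambda^2n}$. Then $\gamma\ge e^{-2\lambda^2n}$, and Proposition~\ref{prop:poly} gives $\mathsf E(\mu_\gamma,\gamma)\le10\lambda^2n+1$.

Take block law $\mu_\gamma$, and condition each site and each edge on the bounds required in Section~\ref{sec:main}. The conditioning has negligible effect, and \eqref{eq:hyp} holds with $\sigma_0=11\lambda^2n$. Apply Proposition~\ref{prop:main}$(1)$ with $\sigma=\sigma_0,\sigma_0/2,\dots$. After $O(\log n)$ steps we reach $\sigma(L)\le n^{-20}$, at a scale
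\[
L_0\le L\le L_0\exp(C\sigma_0+C\log^2n)\le\gamma^{-C}.
\]
Here $C$ is absolute and does not depend on $K$. Put $\eta=R^{-40}$. Proposition~\ref{prop:main}$(2)$ gives
\[
\E_{\mu_\gamma*\nu_\gamma}|G_B(E+i\eta;i,j)|^2\le e^{-cn}.
\]
By Theorem B with $\gamma'=0$, the Gaussian model satisfies $\E|G_B(E+i\eta;i,j)|^2\le R^{-40}$, if $K$ is large.

It remains to pass to real energy. The a priori bound of the fractional moment method \cite{AM,ASFH} states that, for $0<s<1$,
\begin{equation}\label{eq:AM}
\E\big[|G_\Lambda(E;i,j)|^s\,\big|\,\text{all entries except }H_{ii},H_{jj}\big]\le C_sn^{s/2}.
\end{equation}
Hence $\E\|G_B(E)\|^{1/2}\le R^5$. Since $\|G_B(E)-G_B(E+i\eta)\|\le\eta\|G_B(E)\|^2$, we conclude that $\E|G_B(E;i,j)|^{1/4}\le2R^{-5}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
We use the finite-volume argument of \cite{ASFH}. Tile a square of the torus, centered at the site of $i$, of radius $|i-j|/2$. Let $\Lambda$ be the torus with any set of these tiles removed. Let $k$ be an index at distance at least $R$ from the complement of the tiled square, and center $Q$ at its tile. Put $B=\Lambda\cap Q$, and let $B^+$ include one more layer of tiles. Two applications of the resolvent identity give
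\[
G_\Lambda(k,j)=\sum G_B(k,u)H_{uu'}\,G_\Lambda(u',v')\,H_{v'v}\,G_{\Lambda\setminus B^+}(v,j).
\]
The sum has at most $Cn^4R^2$ terms, and $u',v'$ lie in $B^+\setminus B$. Take the power $1/4$, and integrate over $H_{u'u'}$ and $H_{v'v'}$ using \eqref{eq:AM}. The remaining factors are independent. By Theorem C,
\[
\E|G_\Lambda(k,j)|^{1/4}\le\tfrac12\max_v\E|G_{\Lambda\setminus B^+}(v,j)|^{1/4},\qquad|v-k|\le R .
\]
Starting from $k=i$, we can iterate this at least $|i-j|/(2R)-2$ times, and finish with \eqref{eq:AM}. Since $R\le e^{C\lambda^2n}$, the first estimate of Theorem A follows.

By \cite[Theorem A.1]{ASFH}, applied as in \cite{Sch,Dr}, the mean eigenfunction correlator on $[-2+\kappa,2-\kappa]$ is at most $n^C$ times a fixed positive power of $\sup_E\E|G_\Lambda(E;i,j)|^{1/4}$. After enlarging $C$, this gives the second estimate.

Finally let the torus grow. Strong resolvent convergence and Fatou's lemma give, for the operator on $\Z^2$ and $J=(-2+\kappa,2-\kappa)$,
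\[
\E\sup_t\big|\big(e^{-itH}1_J(H)\big)_{ij}\big|\le n^Ce^{-|i-j|/\xi}.
\]
Pure point spectrum in $J$ follows from the RAGE theorem.
\end{proof}

\end{document}
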